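\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,hmargin=1.0in,vmargin=1.0in]{geometry}
\parskip\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Theorem}

\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ov}{\mathrm{ov}}
\newcommand{\Flat}{\mathsf{Flat}}
\newcommand{\sd}{\,\triangle\,}

\begin{document}
\title[Interface Gibbs states]{Existence of Interface Gibbs States in Isotropic Disordered Ferromagnets in Dimensions Three and Higher}
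\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A bigeodesic in planar first passage percolation is an infinite domain wall in a ground state of a disordered ferromagnet, and such walls do not exist. In three dimensions, disorder is predicted to roughen the domain wall and so to defeat Dobrushin's construction of Gibbs states with an interface. We show that such states can exist all the same. For the Ising model with i.i.d.\ couplings on an isotropic random graph in $\R^d$, $d\geq 3$, with disorder of arbitrary strength and at every sufficiently low positive temperature, there is almost surely a continuum of extremal Gibbs states with asymptotically planar interfaces. The proof bounds the roughness exponent of the interface strictly below $2/3$, and then runs Newman's heuristic for bigeodesics in the opposite direction.
\end{abstract}

\maketitle

\section{Introduction}

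We study the following amorphous Ising ferromagnet in dimension $d\geq3$. Its vertex set is a random set $X\subset\R^d$ with three properties.
\begin{itemize}
\item[(X1)] Distinct points of $X$ are at distance at least $1$, and every point of $\R^d$ is within distance $2$ of $X$.
\item[(X2)] The law of $X$ is invariant under the isometries of $\R^d$.
\item[(X3)] $X$ is a $\Z^d$-equivariant function of an i.i.d.\ family $(\zeta_z)_{z\in\Z^d}$. There are radii $\rho_z$, with $\P(\rho_z>t)\leq Ce^{-ct}$, such that $(\zeta_w)_{|w-z|\leq t}$ determines whether $\rho_z\leq t$ and, if so, determines $X\cap(z+[0,1)^d)$.
\end{itemize}
Remark \ref{r:example} gives an example. Fix $r\geq7$ and join two points of $X$ when their distance is at most $r$. Give the edges i.i.d.\ couplings $J_e$ whose law $\fm$ has compact support in $(0,\infty)$ and no atom at the minimum of the support. We rescale so that this minimum is $1$, and call the maximum $b$. The Hamiltonian of $\sigma\in\{\pm1\}^X$ is $-\sum_{e=xy}J_e\sigma_x\sigma_y$, and $\beta$ is the inverse temperature.

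The \emph{contours} of $\sigma$ are the clusters of edges $xy$ with $\sigma_x\neq\sigma_y$ (see Section \ref{s:prelim}). For large $\beta$, under any Gibbs state, each vertex is almost surely enclosed by finitely many finite contours. Erase every finite contour by reversing the spins it encloses, and let $A(\sigma)$ be the set of vertices which then have spin $-1$. For a unit vector $\nu$ let $\sH_\nu=\{x:\nu\cdot x<0\}$. We say that $\sigma$ \emph{has an interface normal to $\nu$} if $A(\sigma)$ is defined and
$$\#\{x\in X:\ |x|<\rho,\ x\in A(\sigma)\sd\sH_\nu\}=o(\rho^d)\qquad\text{as }\rho\to\infty.$$
Changing finitely many spins changes $A(\sigma)$ by a finite set, so these are tail events. They are disjoint for distinct $\nu$. Here is our main result.

\begin{maintheorem}\label{t:main}
Let $d\geq3$. There is $\beta_0<\infty$ such that for each $\beta\geq\beta_0$, almost surely, the model has a continuum of extremal Gibbs states. More precisely, consider the set of $\nu$ for which some extremal Gibbs state is carried by configurations with an interface normal to $\nu$. Its intersection with every nonempty open subset of the sphere has Hausdorff dimension at least $\alpha:=d-3+0.03$.
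\end{maintheorem}

\subsection{Background}
By planar duality, a first passage model on $\Z^2$ has a bigeodesic exactly when the ferromagnet with the same weights has a non-constant ground state; see \cite{ADH} for the history. Basu, Hoffman and Sly \cite{BHS} excluded non-trivial bigeodesics in exponential last passage percolation, and a second proof was given in \cite{BBS}. A recent preprint \cite{OAI} excludes bigeodesics in planar first passage percolation under a moment condition.

In higher dimensions the domain walls are hypersurfaces, and the question is whether an infinite one can be stable. Without disorder, Dobrushin \cite{Dob} showed that it can on $\Z^3$ at low temperature, because the horizontal interface is rigid. Huse and Henley \cite{HH} predicted that random couplings make the three-dimensional interface rough at all temperatures. For the solid-on-solid approximation, Bovier and K\"ulske proved that two-dimensional interfaces have no translation-covariant states \cite{BK96}, while interfaces of dimension three or more are rigid at weak disorder \cite{BK94}. Wehr and Wasielak \cite{WW} excluded fully translation-covariant non-constant ground states on $\Z^d$.

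The closest earlier result is that of Bassan, Gilboa and Peled \cite{BGP}. They construct non-constant ground states on $\Z^d$ when $d\geq4$ and the law of the couplings is sufficiently concentrated. All of these existence proofs show that an interface in a fixed direction is rigid. Theorem \ref{t:main} does not pass through rigidity. This allows it to include $d=3$, strong disorder and positive temperature. The directions it produces depend on the environment.

\subsection{An outline of the argument}
Newman's heuristic, made rigorous in \cite{BHS}, counts the essentially different geodesics across a box of side $L$. The same count can be made for interfaces. If they fluctuate by $L^\xi$, then each of the $d$ parameters of a hyperplane takes $L^{1-\xi}$ distinguishable values. Each of the resulting $L^{d(1-\xi)}$ interfaces occupies a fraction $1/L$ of the box. In the plane $\xi=2/3$, and the geodesics miss a typical point. If $\xi<1-1/d$, however, there are enough interfaces to fill the box. A second moment estimate shows that they fill a positive fraction of it. The estimate is modelled on C\'ordoba's argument for Kakeya sets \cite{Cor}, and its conclusion parallels Marstrand's theorem \cite{Mar} that a set in $\R^3$ containing a plane in every direction has positive measure.

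At positive temperature this is not enough, since an interface with large thermal fluctuations leaves no trace in the infinite volume limit. We therefore count only edges which the interface visits with probability bounded below in the given environment. Put $\kappa=\frac1{4(d+3)}$, and let $\Flat(\nu,\rho_0,K)$ be the event that
$$\#\{x\in X:\ |x|<\rho,\ x\in A(\sigma)\sd\sH_\nu\}\leq K\rho^{d-\kappa}\qquad\text{for all }1\leq\rho\leq\rho_0 .$$
For a measure $\pi$ on the sphere let $I(\pi)=\iint|\nu-\nu'|^{-\alpha}\,\pi(d\nu)\pi(d\nu')$. Theorem \ref{t:main} will follow by compactness from the next statement.

\begin{proposition}\label{p:origin}
Let $\beta\geq\beta_0$ and let $O$ be an open spherical cap of diameter at most $1$. There are $c,C>0$ such that for every large $L$ the following holds on an event of probability at least $c$. There is a measure $\pi$ on $O$ with $\pi(O)\geq c$ and $I(\pi)\leq C$. For $\pi$-almost every $\nu$, the event $\Flat(\nu,L/20,C)$ has probability at least $c$ under the Ising measure in some box containing $\{|x|\leq L/20\}$, with boundary condition $-1$ on a half-space and $+1$ off it.
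\end{proposition}

\subsection*{The roughness exponent}
For $d=3$ the count requires $\xi<2/3$, and most of the paper is spent on this bound. We identify a site $x\in\Z^d$ with the cube $x+[0,1)^d$, and write $\sH=\sH_{e_d}$. A \emph{Dobrushin box of size $L$} is a lattice box $\Lambda$ whose sides are all at least $L$ and whose vertical range contains $[-L,L)$. We write $S$ for the number of sites in its base. Let $\mu_\Lambda$ be the Ising measure in which the spins within distance $r$ of $\Lambda^c$ are fixed to be $-1$ on $\sH$ and $+1$ elsewhere.

Define a lattice copy $\bar A$ of $A=A(\sigma)$ as follows. Outside $\Lambda$ and on its outermost layer, $\bar A$ agrees with $\sH$. Any other site belongs to $\bar A$ if its nearest vertex belongs to $A$ (ties are broken lexicographically). The \emph{height} and the \emph{overhang} at $y\in\Z^{d-1}$ are
$$h(y)=\sum_{t\in\Z}(\one_{\bar A}-\one_{\sH})(y,t),\qquad \ov(y)=\#\{t:\one_{\bar A}(y,t)\neq\one\{t<h(y)\}\}.$$
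Both vanish off the base. Our second main result is the following.

\begin{maintheorem}\label{t:rough}
Let $\beta\geq\beta_0$. For every large $L$ there is a Dobrushin box $\Lambda$ of size $L$, with first side exactly $L$, such that for all $v\in\Z^{d-1}$ and $1\leq\rho\leq L$,
$$\E\,\mu_\Lambda\Big[\sum_y|h(y+v)-h(y)|\Big]\leq C|v|^{0.66}S,\qquad \E\,\mu_\Lambda\Big[\sum_y\min(\ov(y),\rho)\Big]\leq C\rho^{1-2\kappa}S .$$
The constant $C$ does not depend on $L$.
\end{maintheorem}

To prove this we cut the interface into boxes and compare the free energy of each piece with its mean, by concentration and a count of coarse boundary conditions. The scheme is the one used for paths by Kesten \cite{Kes} and Alexander \cite{Ale}. It needs a lower bound on the mean free energy under an arbitrary boundary condition, accurate enough to detect a small tilt. At zero temperature a maximal flow would supply such a bound. At positive temperature there is no flow, and we get the bound by averaging boundary conditions with the help of submodularity (Lemma \ref{l:mean}). One pass through the argument gives only the critical exponent $2/3$. Its output permits a more economical coarse-graining, and a second pass gives $0.66$.

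\subsection*{The lattice model}
We do not prove Theorem \ref{t:main} for i.i.d.\ couplings on $\Z^d$. Isotropy tells us that the surface tension is a multiple of the Euclidean norm, and it lets us reflect boxes in any hyperplane. On the lattice the curvature of the surface tension is not known. Isotropy serves the same purpose for first passage percolation in \cite{BSS}, and Ising energies on isotropic random point sets were homogenized in \cite{ACR}.

\subsection*{Organization of the paper}
Section \ref{s:prelim} collects the low temperature estimates. Section \ref{s:mean} proves the lower bound on the mean free energy, and Section \ref{s:rough} proves Theorem \ref{t:rough}. Proposition \ref{p:origin} and Theorem \ref{t:main} are proved in Section \ref{s:origin}. Throughout, $\beta$ is large. Constants $c,C$ depend on the model and, unless we say otherwise, on $\beta$. We ignore rounding of large parameters to integers.

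\section{Inputs from the random-cluster representation and their consequences}\label{s:prelim}

\begin{remark}\label{r:example}
Let $\Pi_1,\Pi_2,\dots$ be independent unit Poisson processes and $X_0=\emptyset$. Call $x\in\Pi_k$ isolated if no other point of $\Pi_k$ is within distance $1$. To form $X_k$, add to $X_{k-1}$ each isolated $x\in\Pi_k$ whose closed unit ball contains a point at distance more than $2$ from $X_{k-1}$. Then $X=\bigcup_kX_k$ satisfies {\rm(X1)--(X3)}. Indeed, once a cube of diameter at most $1$ has received an isolated point, all of it is within distance $2$ of the current set. So a bounded region stops changing after a number of rounds with geometric tail, and $k$ rounds use information only within distance $3k+1$.
\end{remark}

\subsection{Contours and free energies}
Apart from Lemma \ref{l:conc} and the definition of $\tau$, this section is deterministic. It applies to any point set with boundedly many points per unit cube which comes within distance $3$ of every point, and to any couplings in $[1,b]$.

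Since $r\geq7$, the vertices nearest to the points of a curve form a path. Moreover, a vertex has a neighbour within distance $3$ of any point at distance $4$ from it. It follows that the vertices outside a box, and the vertices inside a large ball, induce connected graphs. Filling a cycle by a cone and subdividing finely shows that the cycle space is generated by cycles of bounded diameter.

Fix a large constant $r_1$, call two edges \emph{adjacent} if they are within distance $r_1$, and call the components of an edge set under this relation its \emph{clusters}. Write $\partial B$ for the set of edges with exactly one endpoint in $B$, and call such a set a \emph{cut}. A cluster of a cut meets each generating cycle an even number of times, so it is itself a cut (compare \cite{Tim}). A finite cut has one finite side, which it \emph{encloses}. For a box $U$ let $E(U)$ be the set of edges with an endpoint in $U$. A cut contained in $E(U)$ encloses only vertices of $U$. For $r_1$ large, all clusters of $\partial\sH\setminus E(U)$ are infinite.

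Consequently Peierls' argument applies both to Gibbs states and to finite volume measures with half-space boundary conditions. Under any of them, a given finite cut $\gamma$ is a contour with probability at most $e^{-2\beta|\gamma|}$, and hence
\begin{equation}\label{e:peierls}
\text{Prob}(\text{a given vertex is enclosed by a finite contour with at least $n$ edges})\leq e^{-\beta n}.
\end{equation}

Let $\phi_U$ be the wired random-cluster measure on $E(U)$. We regard all other edges as open. A set $\omega\subset E(U)$ of closed edges has weight $2^{k(\omega)}\prod_{e\in\omega}(e^{2\beta J_e}-1)^{-1}$, where $k(\omega)$ is the number of finite components after $\omega$ is deleted. We use the following standard facts \cite{Gri}. The measure and its conditionings on edge states satisfy the FKG inequality. Given all other edges, an edge is closed with probability between $e^{-2\beta b}$ and $2e^{-2\beta}$. For $B\subset\R^d$ define the decreasing event
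$$D(U,B)=\{\text{some set $A$ agreeing with $B$ off $U$ has all edges of $\partial A\cap E(U)$ closed}\}.$$
Then $\phi_U(D(U,B))=Z_U^B/Z_U^\emptyset$, where $Z_U^B$ is the sum of $\exp(-2\beta\sum_{e\in\partial A\cap E(U)}J_e)$ over vertex sets $A$ agreeing with $B$ off $U$. Finally, the Ising measure with boundary spins $-1$ on $B$ and $+1$ off $B$ can be coupled with $\phi_U(\,\cdot\mid D(U,B))$ so that all edges of $E(U)$ with unequal spins are closed.

For a box $Q$ let $Q^\circ$ be the set of points at distance more than $r$ from $Q^c$, and put
$$T(Q,B)=-\log\phi_{Q^\circ}(D(Q^\circ,B))\geq0 .$$
This depends only on the environment in $Q$ and on $B\cap(Q\setminus Q^\circ)$, and $T(Q,B)=T(Q,B^c)$. For deterministic $B$ we write $\bar T(Q,B)=\E T(Q,B)$.

\begin{lemma}\label{l:basic}
\begin{enumerate}
\item[(i)] $|T(Q,B)-T(Q,B')|\leq C\,\#\{x\in X\cap(Q\setminus Q^\circ):x\in B\sd B'\}$.
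\item[(ii)] For any family of disjoint boxes $Q_j\subset Q$, possibly empty,
$$T(Q,B)\leq\sum_jT(Q_j,B)+2\beta b\,\Big|\big(\partial B\cap E(Q^\circ)\big)\setminus\bigcup_jE(Q_j^\circ)\Big|.$$
\item[(iii)] If $u=\sum_{j=1}^n\one_{B_j}$, then $\sum_{j=1}^nT(Q,B_j)\geq\sum_{k=1}^nT(Q,\{u\geq k\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is clear from the formula for $Z_U^B$. For (ii), $D(Q^\circ,B)$ occurs if every $D(Q_j^\circ,B)$ occurs and the remaining edges of $\partial B\cap E(Q^\circ)$ are closed. Apply the FKG inequality, and note that $\phi_{Q_j^\circ}$ is $\phi_{Q^\circ}$ conditioned on an increasing event. For (iii), the weight of a cut is submodular in $A$, so the four functions theorem \cite{AD} gives $Z_U^{B\cup B'}Z_U^{B\cap B'}\geq Z_U^BZ_U^{B'}$. Replacing pairs of sets by their union and intersection turns $(B_j)$ into the level sets of $u$ after finitely many steps.
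\end{proof}

\begin{lemma}\label{l:markov}
Let $F\subset E(U)$, and let $\cC$ be the union of the closed clusters that meet $F$. Let $F^+$ consist of $F$, $\cC$ and the edges adjacent to $\cC$. Under $\phi_U$, given $\cC$, the set $\omega\setminus\cC$ has law $\phi_U(\,\cdot\mid F^+\text{ open})$.
\end{lemma}

\begin{proof}
The number $2^{k(\omega)}$ counts the cuts contained in $\omega$. Clusters of cuts are cuts, so the weight of $\omega$ is the product of the weights of its clusters. Given $\cC$, the only constraint on $\omega\setminus\cC$ is that it avoids $F^+$.
\end{proof}

\subsection{The size of the interface}
We use a familiar lattice animal bound.

\begin{lemma}\label{l:count}
Consider the $k$-element sets of sites, or of edges, which lie within a fixed distance of some connected set of at most $P$ sites containing a given site. There are at most $(CP/k)^{dk}$ of them.
\end{lemma}

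\begin{proof}
Necessarily $k\leq CP$. List the elements along a depth-first tour of the connected set. The successive displacements have $dk$ integer coordinates, whose absolute values sum to at most $CP$.
\end{proof}

For a Dobrushin box $\Lambda$ and $\sigma$ sampled from $\mu_\Lambda$, the set $A$ agrees with $\sH$ off $\Lambda^\circ$, and $\partial A$ is the union of the infinite contours. Let $\cI=\partial A\cap E(\Lambda^\circ)$. An infinite contour can leave $E(\Lambda^\circ)$ only through $\partial\sH$. Hence $\cI$ and the cross-section $\Lambda\cap\{x_d=0\}$ lie within bounded distance of a connected set of at most $C(|\cI|+S)$ sites which contains a fixed site. Define the surface tension
$$\tau=\liminf_{n\to\infty}\,(2n)^{1-d}\,\bar T([-n,n)^d,\sH).$$

\begin{lemma}\label{l:size}
There is $C_0$, independent of $\beta$, such that $\mu_\Lambda(|\cI|=n)\leq e^{-n}$ for all $n>C_0S$. Moreover $0<\tau<\infty$.
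\end{lemma}

\begin{proof}
The edges of $\cI$ are closed in the coupling. So Lemma \ref{l:count} gives
$$\mu_\Lambda(|\cI|=n)\leq C^{n+S}(2e^{-2\beta})^ne^{T(\Lambda,\sH)},$$
and Lemma \ref{l:basic}(ii) gives $T(\Lambda,\sH)\leq C\beta S$, with $C$ independent of $\beta$. This proves the first claim and $\tau<\infty$. Every vertical line passes near an edge of $\partial A$, so $|\cI|\geq cS$ in a large box, with $c$ independent of $\beta$. Summing the display over $n\geq cS$ gives $T(\Lambda,\sH)\geq S$ for large $\beta$.
\end{proof}

\subsection{Concentration at the scale of the area}
A \emph{plaquette} of a set of sites $B$ is a unit face between a site of $B$ and a site of $B^c$. Let $\ell$ be large and $R=\log^2\ell$.

Index the couplings by pairs of cubes of the grid $d^{-1}\Z^d$, and include them in the variables $\zeta_z$. We \emph{truncate} the environment by replacing $X$ with $d^{-1}\Z^d$ in each unit cube with $\rho_z>R$. The deterministic statements above apply to the truncated environment. Resampling $\zeta_z$ alters it only within distance $2R$ of $z$. Let $T^R$ be the free energy in this environment.

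\begin{lemma}\label{l:conc}
Let $Q$ be a lattice box with sides at most $\ell^2$, and let $B$ be a set of sites with at most $n$ plaquettes inside $Q$, where $n\geq1$. Then for $t>0$,
$$\P\big(T^R(Q,B)\leq\E T^R(Q,B)-t\big)\leq\exp\big(-t^2/(R^Cn)\big).$$
\end{lemma}

\begin{proof}
Write $T=T^R(Q,B)$, $\phi=\phi_{Q^\circ}$ and $D=D(Q^\circ,B)$. Let $T_z$ be the value of $T$ after $\zeta_z$ is resampled. By \cite[Corollary 3]{BLM}, an almost sure bound $\sum_z(T_z-T)_+^2\leq V$ implies $\P(T<\E T-t)\leq e^{-t^2/4V}$. We prove such a bound with $V=R^Cn$.

Only sites $z$ within distance $2R$ of $Q$ matter. Always $|T_z-T|\leq CR^d$, since $O(R^d)$ spins and edges change. Call $z$ \emph{far} if $\one_B$ is constant on the part of $Q$ within distance $R^2$ of $z$. At most $R^Cn$ sites are not far.

Let $z$ be far. Changing $B$ outside $Q$, we may assume that $\one_B$ is constant on the whole ball of radius $R^2$ about $z$. Let $F$ be the set of edges of $E(Q^\circ)$ with an endpoint within distance $3R$ of $z$. Let $\mathcal L_z$ be the event that a closed cluster meeting $F$ has at least $R$ edges.

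Suppose that $D\setminus\mathcal L_z$ occurs, with witness $A$, and let $\cC$ be as in Lemma \ref{l:markov}. No edge of $\partial A\setminus\cC$ is adjacent to $\cC$. Thus $\partial A\cap\cC$ is a cut, and it encloses only vertices of $Q^\circ$. Reversing them shows that $D$ still occurs when $\cC$ is opened. Lemma \ref{l:markov} and the FKG inequality give
$$\phi(D\setminus\mathcal L_z)\leq\phi(D\mid F\text{ open}).$$
Opening $F$ contracts the vertices within distance $3R$ of $z$ to one point, so the right side is unchanged when $\zeta_z$ is resampled. (If the altered region meets the complement of $Q^\circ$, then this point is attached to the boundary, with the same sign, in both environments.) By the FKG inequality in the resampled environment, the right side is at most $e^{-T_z}$. Therefore $T_z-T\leq-\log(1-\phi(\mathcal L_z\mid D))$. Together with the trivial bound, this gives
$$(T_z-T)_+^2\leq CR^{2d}\phi(\mathcal L_z\mid D).$$

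Let $N$ be the number of edges in closed clusters with at least $R$ edges. Then
$$\phi(N=k)\leq(C\ell^{2d})^{k/R}C^k(2e^{-2\beta})^k\leq e^{-k},$$
with $C$ independent of $\beta$. So the mean of $N$ given $D$ is at most $T+C$, which is at most $Cn$ by Lemma \ref{l:basic}(ii). Since $\sum_z\one_{\mathcal L_z}\leq CR^dN$, the required bound follows.
\end{proof}

\section{A tilted interface is expensive on average}\label{s:mean}

Let $Q$ be a lattice box with sides $a_1,\dots,a_d$. Its \emph{rim} consists of its outermost $w=\lceil3r\rceil$ layers of sites. For a set of sites $B$ define the \emph{vector area}
$$N_i(Q,B)=\sum_{x\in Q}\big(\one_B(x)-\one_B(x+e_i)\big),\qquad 1\leq i\leq d.$$
Let $\lambda(Q,B)$ be the number of plaquettes of $B$ which bound a site of the rim, plus the sum of $\min(|F\cap B|,|F\setminus B|)$ over the top and bottom layers $F$ of $Q$. Let $\tau_a\in[0,C]$ be the infimum of $\bar T(\Lambda,\sH)/S$ over Dobrushin boxes of size $a$ whose first side equals $a$. The goal of this section is the following bound.

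\begin{lemma}\label{l:mean}
For every $Q$, every $B$ and every $i<d$, with $N_j=N_j(Q,B)$,
$$\bar T(Q,B)\geq\max\Big\{\tau\sqrt{N_i^2+N_d^2},\ \tau_{a_1}N_d\Big\}-C\lambda(Q,B).$$
\end{lemma}

We begin with boundary conditions which can be continued periodically.

\begin{lemma}\label{l:periodic}
Let $\Gamma\subset\Z^d$ be a lattice of rank $d-1$, and let $W$ be a lattice box whose $\Gamma$-translates are disjoint. Let $B$ be a $\Gamma$-invariant set of sites which, beyond a bounded distance from the span of $\Gamma$, agrees with a half-space bounded by that span. Suppose that at most $p$ plaquettes of $B$ per period lie outside the translates of $W$ or bound sites of their rims. Then $\bar T(W,B)\geq\tau\operatorname{covol}(\Gamma)-Cp$.
\end{lemma}

\begin{proof}
Take a cube of side $2n$ centred at the origin, with a face parallel to $\Gamma$. By isotropy and Lemma \ref{l:basic}(i), its mean free energy with boundary condition $B$ is at least $(\tau-o(1))(2n)^{d-1}$. Apply Lemma \ref{l:basic}(ii) to the translates of $W$ inside the cube, and let $n\to\infty$.
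\end{proof}

A general boundary condition does not match its translates. We make it periodic in $d-2$ directions by reflection, and then average it by Lemma \ref{l:basic}(iii). The second step is Jensen's inequality for the convex extension of a submodular function \cite{Lov}.

\begin{proof}[Proof of Lemma \ref{l:mean}]
By symmetry take $i=1$. If some side is at most $2w$, then the rim is all of $Q$ and $|N_j|\leq\lambda$, so there is nothing to prove.

Otherwise, change $B$ so that it does not depend on the normal coordinate in the $w$ layers next to each face. Change it further so that the top $w$ layers are all in $B$ or all in $B^c$, and likewise the bottom $w$ layers. At most $C\lambda$ sites are affected, so $\bar T$, $N_j$ and $\lambda$ change by at most $C\lambda$. At the same cost, we may take $N_j$ to be the number of sites of $B$ in the first layer of $Q$ in direction $j$ minus the number in the last.

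Assume $Q=\prod_j[0,a_j)$ and put $a'=a_2\cdots a_{d-1}$. Extend $B\cap Q$ to a subset $\tilde B$ of the slab $\{0\leq x_1<a_1\}$, by constants in the vertical direction and by repeated reflection in the directions $2,\dots,d-1$. For $M\geq a_d$ and $M'=M+a_1+a_d$ let
$$V=\Big(\{0\}\times\prod_{j=2}^{d-1}[0,2a_j)\times[-M,M]\Big)\cap\Z^d,\qquad W=[0,a_1)\times[0,n)^{d-2}\times[-M',M').$$
Thus $|V|=2^{d-2}a'(2M+1)$. Let $u=\sum_{v\in V}\one_{\tilde B+v}$ and $U_k=\{u\geq k\}$. The sum covers a full horizontal period, so $u$ depends only on $x_1$ and $x_d$.

We bound each $\bar T(W,\tilde B+v)$ by Lemma \ref{l:basic}(ii), using the reflected copies of $Q+v$ inside $W$. Lemma \ref{l:basic}(iii) then gives
\begin{equation}\label{e:jensen}
\bar T(Q,B)+C\lambda\ \geq\ \frac{a'}{|V|}\sum_{k=1}^{|V|}\liminf_{n\to\infty}\,n^{2-d}\,\bar T(W,U_k).
\end{equation}
Let $f_0(t)$ and $f_1(t)$ be the numbers of sites of $\tilde B$ at height $t$, with $0\leq x_j<a_j$ for $1<j<d$, in the layers $x_1=0$ and $x_1=a_1-1$. On the corresponding sides of the rim of $W$, the function $u$ equals
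$$u_\iota(t)=2^{d-2}\sum_{|j|\leq M}f_\iota(t-j),\qquad\iota=0,1 .$$

\textbf{Case 1: the bottom of $Q$ is in $B$ and the top is in $B^c$.} Here $N_d=a_1a'$, and $f_\iota(t)$ equals $a'$ for $t<0$ and $0$ for $t\geq a_d$. Since $M\geq a_d$,
$$u_\iota(t)-u_\iota(t+1)=2^{d-2}\big(f_\iota(t-M)-f_\iota(t+M+1)\big)\geq0 .$$
So on the two sides $U_k$ has the form $\{x_d<t_0(k)\}$ and $\{x_d<t_1(k)\}$, with $t_\iota(k)\in[-M,M+a_d]$. Moreover
$$\sum_k\big(t_0(k)-t_1(k)\big)=\sum_t\big(u_0(t)-u_1(t)\big)=|V|N_1/a' .$$
The set $U_k$ continues periodically under the lattice generated by $a_1e_1+(t_1(k)-t_0(k))e_d$ and $ne_2,\dots,ne_{d-1}$. Lemma \ref{l:periodic} applies with $p=Cn^{d-2}+O(n^{d-3})$. Hence the $k$-th term of the sum in \eqref{e:jensen} is at least $\tau\sqrt{a_1^2+(t_0(k)-t_1(k))^2}-C$. By convexity, the right side of \eqref{e:jensen} is at least $\tau\sqrt{N_d^2+N_1^2}-Ca'$. Each vertical line in the layer $x_1=0$ crosses a plaquette, so $a'\leq\lambda$. This gives the first bound.

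For the second bound, enlarge the family $(\tilde B+v)_{v\in V}$ by its mirror image in $\{x_1=a_1/2\}$. Then \eqref{e:jensen} holds with $2|V|$ in place of $|V|$, and $t_0(k)=t_1(k)$. On the rim of $W$, apart from $O(n^{d-3})$ sites, $U_k$ now agrees with a horizontal half-space. Its boundary is at least $a_1$ from the top and bottom of $W$. So each term is at least $\tau_{a_1}a_1$, as required.

If top and bottom are interchanged, the first bound follows by passing to $B^c$, and the second is trivial.

\textbf{Case 2: the top and bottom agree.} Here $N_d=0$, and passing to $B^c$ if necessary we may assume that both are in $B^c$. For $|t|\leq M-a_d$ the functions $u_0$ and $u_1$ are constant, and they differ by $2^{d-2}N_1$. So for $2^{d-2}|N_1|$ values of $k$, the set $U_k$ contains one side of $W$ and avoids the other throughout this range of heights.

On the rim of $W$, such a $U_k$ agrees with a half-space normal to $e_1$, apart from $C_Qn^{d-2}+O(n^{d-3})$ sites, where $C_Q$ does not depend on $M$. By Lemma \ref{l:basic}(i) and Lemma \ref{l:periodic}, its term in \eqref{e:jensen} is at least $2M\tau-C'_Q$. Letting $M\to\infty$ gives $\bar T(Q,B)+C\lambda\geq\tau|N_1|$.
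\end{proof}

\section{The roughness exponent is less than $2/3$}\label{s:rough}

In this section $\Lambda$ is a Dobrushin box of size $L$, the scale $\ell\leq L$ is large, and $R=\log^2\ell$. We write $x\lesssim y$ for $x\leq CR^Cy$.

Tile $\R^d$ by boxes with horizontal sides $\ell$ and height $\ell^2$, shifted by an independent uniform element of $\Z^d$ modulo the periods. Let $\cQ$ be the set of their intersections with $\Lambda$. We call the hyperplanes of the tiling \emph{walls}.

Let $\psi=\mu_\Lambda(\,\cdot\mid|\cI|\leq C_0S)$, so that $\psi\leq2\mu_\Lambda$ by Lemma \ref{l:size}. We write $\bE$ for expectation over the environment, $\psi$ and the shift. Each plaquette of $\bar A$ in $\Lambda$ is near $\cI$ or near the cross-section, so under $\psi$ there are at most $CS$ of them.

The next proposition converts a bound on horizontal increments into a bound on tilts.

\begin{proposition}\label{p:tilt}
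Let $1\leq m\leq s\leq\ell$, and suppose that
\begin{equation}\label{e:hyp}
\bE|\bar A\sd(\bar A+v)|\lesssim mS\qquad\text{for all horizontal $v\in\Z^d$ with $|v|_\infty\leq s$.}
\end{equation}
Then for each $i<d$, with $N_j=N_j(Q,\bar A)$,
$$\bE\sum_{Q\in\cQ}\max\Big\{\tau\sqrt{N_i^2+N_d^2},\ \tau_{a_1(Q)}N_d\Big\}-\bar T(\Lambda,\sH)\ \lesssim\ \Big(\frac m\ell+\frac1{\sqrt{\ell s}}\Big)S .$$
\end{proposition}

We first show how this implies Theorem \ref{t:rough}.

\begin{proof}[Proof of Theorem \ref{t:rough}]
Call a Dobrushin box of size $L$ \emph{efficient} if $\bar T(\Lambda,\sH)\leq(\tau+L^{-0.68})S$, and let $\Lambda$ be efficient. Put $g_i(x)=\one_{\bar A}(x)-\one_{\bar A}(x+e_i)$. Let $K_\ell g(x)$ be the average of $g$ over $x+[0,\ell)^{d-1}\times[0,\ell^2)$.

Note that $\sum_QN_d=S$. Suppose that $\bE\sum_Q(\sqrt{N_i^2+N_d^2}-N_d)\leq\delta S$ with $\delta\leq1$. Then $\bE\sum_Q(N_d)_-\leq\delta S$, and the Cauchy--Schwarz inequality gives $\bE\sum_Q|N_i|\leq\sqrt{3\delta}\,S$. Outside $\Lambda$ we have $g_i=0$ for $i<d$, and $g_d\geq0$. Averaging over the shift therefore yields
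\begin{equation}\label{e:tilt}
\bE\|K_\ell g_i\|_1\leq\sqrt{3\delta}\,S,\qquad\bE\|(K_\ell g_d)_-\|_1\leq\delta S .
\end{equation}

\textbf{First pass.} The bound on the number of plaquettes gives \eqref{e:hyp} with $m=s=\ell^{1/3}$. By Proposition \ref{p:tilt} and efficiency, \eqref{e:tilt} holds with $\delta\lesssim\ell^{-2/3}$.

\textbf{Second pass.} Let $f=\one_{\bar A}-\one_{\sH}$ and $\ell_0=\ell^{3/19}$. For horizontal $v$, the first pass at scale $\ell_0$ gives
$$\bE|\bar A\sd(\bar A+v)|\leq2\bE\|f-K_{\ell_0}f\|_1+|v|_\infty\sum_{i<d}\bE\|K_{\ell_0}g_i\|_1\lesssim\big(\ell_0^2+|v|_\infty\ell_0^{-1/3}\big)S .$$
So \eqref{e:hyp} holds with $m=\ell^{6/19}$ and $s=\ell^{7/19}$. The error in Proposition \ref{p:tilt} is then $\lesssim\ell^{-13/19}S$. Since $13/19>0.68$, we obtain \eqref{e:tilt} with $\delta=C\ell^{-0.68}$. After enlarging $C$, this holds for all $1\leq\ell\leq L$.

\textbf{An efficient box of width $L$.} Fix $L$ large. Take cubes $[-n,n)^d$ along a sequence which realizes $\tau$. For large $n$ they are efficient boxes of size $L$. Apply Proposition \ref{p:tilt} to them with $\ell=L$ and the parameters of the second pass.

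The sum of $N_d$ over a vertical column of boxes is the area of its base. The columns with $a_1(Q)=L$ cover all but a fraction $O(L/n)$ of the base. Letting $n\to\infty$ gives $\tau_L-\tau\lesssim L^{-13/19}$. Hence there is an efficient box whose first side equals $L$. Let $\Lambda$ be this box from now on.

\textbf{Heights.} Let $h_\ell(y)$ be the average of $h$ over $y+[0,\ell)^{d-1}$. Then $h_\ell(y)-h_\ell(y+e_i)=\sum_tK_\ell g_i(y,t)$, so $\bE\|\nabla h_\ell\|_1\leq C\ell^{-0.34}S$ for $\ell\leq L$. The function $h_{2\ell}$ is an average of translates of $h_\ell$ by at most $C\ell$, so $\bE\|h_{2\ell}-h_\ell\|_1\leq C\ell^{0.66}S$.

For $1\leq|v|\leq L$ choose a power of two $\ell\in(|v|/2,|v|]$. Since $h_1=h$,
$$\bE\|h(\cdot+v)-h\|_1\leq2\bE\|h-h_\ell\|_1+|v|\,\bE\|\nabla h_\ell\|_1\leq C|v|^{0.66}S .$$
For $v=Le_1$ the two functions have disjoint supports. Thus $\bE\|h\|_1\leq CL^{0.66}S$, which settles the case $|v|>L$.

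\textbf{Overhangs.} Call a site $y$ of the base \emph{regular} if $\sum_t(K_\ell g_d)_-(y,t)<1$ and at most $\ell^d$ plaquettes of $\bar A$ lie in the column over $y+[0,\ell)^{d-1}$. The expected number of irregular sites is at most $C\ell^{-1/2}S$.

Let $y$ be regular. The function $t\mapsto K_\ell\one_{\bar A}(y,t)$ never climbs from $0$ to $1$. Outside a set of at most $\ell^{d+2}$ heights it takes values in $\{0,1\}$ and equals $\one_{\bar A}(y,t)$. So the column of $\bar A$ over $y$ differs from a half-line in at most $\ell^{d+2}$ places, and $\ov(y)\leq2\ell^{d+2}$. Choosing $\ell=\rho^{1/(d+3)}$ gives $\bE\sum_y\min(\ov(y),\rho)\leq C\rho^{1-2\kappa}S$.

Finally, both sums in the theorem are at most $2|\bar A\sd\sH|\leq CS(|\cI|+1)$. By Lemma \ref{l:size}, the event $|\cI|>C_0S$ contributes only $O(1)$ to their means.
\end{proof}

\subsection{Proof of Proposition \ref{p:tilt}}
The first step is to show that the free energies of the pieces of the interface add up to little more than the total.

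\begin{lemma}\label{l:cut}
We have $\bE\sum_{Q\in\cQ}T(Q,A)-\bar T(\Lambda,\sH)\lesssim S/\ell$.
\end{lemma}

\begin{proof}
Fix the environment and the shift. Let $\cW$ be the set of points within distance $R$ of a wall, and let $Y$ be the set of edges of $\cI$ with an endpoint in $\cW$. The vertices in $\cW$ form a connected set which reaches outside $\Lambda$. Hence $Y$ determines $A$ on $\cW$, and so determines every $T(Q,A)$.

For each possible value $y$ of $Y$ fix a corresponding set $A_y$. Put $U_Q=Q^\circ\setminus\cW$, $D_Q=D(U_Q,A_y)$ and $\phi=\phi_{\Lambda^\circ}$. In the coupling, $Y=y$ implies every $D_Q$. Therefore
\begin{equation}\label{e:label}
\psi(Y=y)\leq2e^{T(\Lambda,\sH)}\phi\Big(\bigcap_QD_Q\Big).
\end{equation}

Fix $Q$ and apply Lemma \ref{l:markov} with $F=E(\Lambda^\circ)\setminus E(Q^\circ)$. The set $F^+$ can meet $E(U_Q)$ only if there is a chain of $cR$ closed edges in $E(Q^\circ)\setminus E(U_Q)$. Given the states of $F$ and $E(U_Q)$, this has probability at most $C\ell^{d+1}e^{-cR}\leq\frac12$. So Lemma \ref{l:markov} and the FKG inequality give
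$$\phi(D_Q\mid\text{the states of }F)\leq2\phi(D_Q\mid F\text{ open})=2\phi_{Q^\circ}(D_Q)\leq2e^{2\beta b|y\cap E(Q^\circ)|}e^{-T(Q,A_y)} .$$
For the last inequality, note that $D(Q^\circ,A_y)$ occurs if $D_Q$ occurs and $y\cap E(Q^\circ)$ is closed.

Use this bound successively for the boxes with $T(Q,A_y)>0$. Such a box is within distance $2R$ of an edge of $y$ or of the plane $x_d=0$, so there are at most $C(|y|+S/\ell)$ of them. Substituting in \eqref{e:label} and averaging over $y$, we get
$$\psi\Big[\sum_QT(Q,A)\Big]\leq T(\Lambda,\sH)+\operatorname{Ent}_\psi(Y)+C\psi[|Y|]+CS/\ell ,$$
where $\operatorname{Ent}$ is Shannon entropy. By Lemma \ref{l:count},
$$\operatorname{Ent}_\psi(Y)\leq\log(C_0S+1)+d\,\psi\big[|Y|\log(CS/|Y|)\big]\leq d\log\ell\;\psi[|Y|]+CS/\ell .$$
A given edge has an endpoint in $\cW$ with probability at most $CR/\ell$. So $\bE|Y|\lesssim S/\ell$, and the lemma follows.
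\end{proof}

\begin{proof}[Proof of Proposition \ref{p:tilt}]
\textbf{Step 1: coarse-graining.} Partition $\Z^d$ into \emph{cells}, the translates of $[0,s)^{d-1}\times[0,m)$ by multiples of its sides. Define a union of cells $B$ as follows. On cells within distance $w+1$ of $\Lambda^c$ let $B$ agree with $\sH$. Include any other cell if most of its sites are in $\bar A$.

By the triangle inequality, \eqref{e:hyp} extends to $|v|_\infty\leq Cs$. Within distance $Cs$ of $\Lambda$, the same bound holds for vertical shifts by at most $Cm$, by the count of plaquettes. The error of the majority rule on a cell $\mathsf c$ is at most $|\mathsf c|^{-1}\sum_{x,x'\in\mathsf c}|\one_{\bar A}(x)-\one_{\bar A}(x')|$. Each site $x\in\Lambda$ in a cell near $\Lambda^c$ is moved out of $\Lambda$ by one of $2d$ such shifts $v$ along the axes, and then $\one_{\sH}(x)=\one_{\bar A}(x+v)$. It follows that
\begin{equation}\label{e:approx}
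\bE|\bar A\sd B|\lesssim mS .
\end{equation}

Call a face between two cells \emph{active} if it separates $B$ from $B^c$. If the face between $\mathsf c$ and $\mathsf c+v$ is active, then every $x\in\mathsf c$ lies in $\bar A\sd B$, in $(\bar A\sd B)-v$ or in $\bar A\sd(\bar A-v)$. A cell has $ms^{d-1}$ sites. So the expected number of active faces meeting $\Lambda$ is $\lesssim S/s^{d-1}$, and the expected number of plaquettes of $B$ meeting $\Lambda$ is $\lesssim S$.

Let $n_Q$ be the number of plaquettes of $B$ inside $Q$. Let $k_Q$ be the number of active faces which separate two neighbouring sites of its rim. The set $B$ is independent of the shift, and it agrees with $\sH$ on the rim of $\Lambda$. An active face comes within distance $w$ of a wall with probability at most $Cs/\ell$. Since $d\geq3$, we obtain
\begin{equation}\label{e:counts}
\bE\sum_Qn_Q\lesssim S,\qquad\bE\sum_Qk_Q\lesssim\frac S{\ell s^{d-2}}\leq\frac S{\ell s},\qquad\bE\sum_Q\lambda(Q,B)\lesssim\frac S\ell .
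\end{equation}
In the last bound, the top and bottom layers are handled by the isoperimetric inequality in a box. Each layer $F$ has $\min(|F\cap B|,|F\setminus B|)$ at most $C\ell$ times the number of plaquettes within $F$. A given layer is next to a horizontal wall with probability at most $2/\ell^2$, and the top and bottom layers of $\Lambda$ contribute nothing.

A vertex of $Q\setminus Q^\circ$ at which $A$ and $B$ differ lies in $\Lambda^\circ$, and hence within distance $r$ of a wall. The sets $A$ and $\bar A$ differ at no more than $CS$ vertices. Also $N_j(Q,\cdot)$ depends only on two layers of sites at opposite faces of $Q$. So \eqref{e:approx} and Lemma \ref{l:basic}(i) give
\begin{equation}\label{e:replace}
\bE\sum_Q\Big(|T(Q,A)-T(Q,B)|+\sum_j|N_j(Q,\bar A)-N_j(Q,B)|\Big)\lesssim\frac{mS}\ell .
\end{equation}

\textbf{Step 2: comparison with the mean.} Fix the shift. For a large constant $C_1$, call $Q$ \emph{good} if truncation does not alter the environment in $Q$ and
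$$T^R(Q,B')\geq\bar T(Q,B')-R^{C_1}\sqrt{n_Q(B')k_Q(B')}\qquad\text{for every union of cells }B'.$$
Both free energies depend only on the trace of $B'$ on the rim, and both vanish if $k_Q(B')=0$. The rim is connected, so at most $\ell^{Ck}$ traces have $k_Q=k\geq1$. For each trace, apply Lemma \ref{l:conc} to a representative with the least $n_Q$. By (X3), $|\E T^R-\bar T|\leq1$. A union bound now shows that $Q$ is bad with probability at most $e^{-cR}$.

Goodness depends only on the variables $\zeta_z$ within distance $3R$ of $Q$. So among any $j$ boxes, at least $2^{-d}j$ are good or bad independently. Index the boxes by $\Z^d$. Those with $k_Q(B)\geq1$ are within distance $C\ell$ of $\cI$ or of the cross-section. Their indices therefore lie within bounded distance of a connected set of at most $CS$ indices which contains a fixed one.

By Lemma \ref{l:count}, the probability that at least $j$ of these boxes are bad is at most $(CS/j)^{dj}e^{-cRj}$. This is at most $e^{-cRj/2}$ when $j\geq S\ell^{-d-2}$. So the expected number of bad ones is at most $CS\ell^{-d-2}$. Since $\bar T(Q,B)\leq C\ell^{d+1}$, the Cauchy--Schwarz inequality and \eqref{e:counts} give
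\begin{equation}\label{e:anneal}
\bE\sum_Q\big(\bar T(Q,B)-T(Q,B)\big)\lesssim\frac S{\sqrt{\ell s}}+\frac S\ell .
\end{equation}
Here $\bar T(Q,B)$ is the deterministic function $\bar T(Q,\cdot)$ evaluated at the random set $B$.

To finish, apply Lemma \ref{l:mean} to each $\bar T(Q,B)$. Then use \eqref{e:counts}, \eqref{e:anneal}, \eqref{e:replace} and Lemma \ref{l:cut}.
\end{proof}

\section{A pinned interface passes through the origin}\label{s:origin}

Put $\xi=0.663$. The next lemma extracts from Theorem \ref{t:rough} a positive fraction of the interface which is flat at every scale and which survives thermal fluctuations. We identify an edge with its midpoint when we speak of its position.

\begin{lemma}\label{l:pinned}
Let $\beta\geq\beta_0$. There are $\eta,c,C>0$ such that the following holds for every large $L$. There are a Dobrushin box $\Lambda\supset\{|x|\leq L/5\}$ and a set of edges $\cG=\cG(X,\sigma)$ in $\{|x|\leq L/100\}$ with these properties.
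\begin{enumerate}
\item[(a)] For $x,x'\in\cG$ we have $|x_d|\leq CL^\xi$ and $|x_d-x'_d|\leq C(1+|x-x'|^\xi)$.
\item[(b)] For $x\in\cG$, the configuration seen from $x$ satisfies $\Flat(e_d,L/10,C)$.
\item[(c)] With $G(e)=\mu_\Lambda(e\in\cG)$, we have $\E\sum_eG(e)\one\{G(e)\geq\eta\}\geq cL^{d-1}$.
\end{enumerate}
\end{lemma}

The proof is given in Section \ref{s:pinned}. We first use the lemma to finish the argument.

\begin{proof}[Proof of Proposition \ref{p:origin}]
For $\nu\in O$ choose, measurably, a rotation taking $e_d$ to $\nu$. For $t\in[0,L]$, follow it by the translation by $t\nu$. Carry out the construction of Lemma \ref{l:pinned} in these coordinates, always in the same environment. This gives a measure $\mu_{\nu,t}$, a set $\cG_{\nu,t}$ and a function $G_{\nu,t}$. For $x\in\Z^d$ define a measure on $O$ by
$$\pi_x(d\nu)=\Big(\int_0^L\sum_{e\in x+[0,1)^d}G_{\nu,t}(e)\one\{G_{\nu,t}(e)\geq\eta\}\,dt\Big)d\nu .$$
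It vanishes unless $|x|\leq2L$. By isotropy and (c),
\begin{equation}\label{e:first}
\E\sum_x\pi_x(O)\geq cL^d .
\end{equation}

To bound the energy, take $\nu,\nu'\in O$ with $\theta=|\nu-\nu'|>0$. Sample $\cG_{\nu,t}$ and $\cG_{\nu',t'}$ independently given the environment. Let $\mathcal Z$ be the set of sites whose cubes meet both. By (a), $\mathcal Z$ is empty unless $|t-t'|\leq C(\theta L+L^\xi)$.

Partition the orthogonal complement of $\operatorname{span}(\nu,\nu')$ into unit cubes, and classify the sites of $\mathcal Z$ by their projections. There are at most $CL^{d-2}$ classes. For $x,x'$ in the same class, (a) gives
$$|x-x'|\leq C+C\theta^{-1}\big(|\nu\cdot(x-x')|+|\nu'\cdot(x-x')|\big)\leq C\theta^{-1}(1+|x-x'|^\xi).$$
So a class has diameter at most $C\min(L,\theta^{-1/(1-\xi)})$. By (a) again, boundedly many sites of $\mathcal Z$ project to any unit cube of $\nu^\perp$. Therefore $|\mathcal Z|\leq CL^{d-2}\min(L,\theta^{-1/(1-\xi)})$.

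Treating $\theta\geq L^{\xi-1}$ and $\theta<L^{\xi-1}$ separately, we find that the mean of $|\mathcal Z|$, integrated over $t$ and $t'$, is at most $CL^d\theta^{-\xi/(1-\xi)}$. A unit cube contains boundedly many edges, so
\begin{equation}\label{e:second}
\sum_xI(\pi_x)\leq CL^d\iint_{O\times O}|\nu-\nu'|^{-\alpha-\xi/(1-\xi)}\,d\nu\,d\nu'\leq CL^d .
\end{equation}
The integral converges because $\xi/(1-\xi)<1.97$ and $\alpha+1.97=d-1$.

Now choose $x$ uniformly among the sites with $|x|\leq2L$. By \eqref{e:first} and \eqref{e:second}, $\pi_x(O)$ has mean at least $c$ and $I(\pi_x)$ has mean at most $C$. Also $\pi_x(O)^2\leq I(\pi_x)$. The Paley--Zygmund and Markov inequalities give a deterministic $x$ with $\P(\pi_x(O)\geq c,\ I(\pi_x)\leq C)\geq c$.

For $\pi_x$-almost every $\nu$ there are $t$ and an edge $e$ in the cube of $x$ with $G_{\nu,t}(e)\geq\eta$. Moving the centre by a bounded distance changes the count in the definition of $\Flat$ by $O(\rho^{d-1})$. So by (b), with $\mu_{\nu,t}$-probability at least $\eta$, the configuration seen from $x$ satisfies $\Flat(\nu,L/20,C)$. Translating $x$ to the origin completes the proof.
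\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix a cap $O$. With probability at least $c$, the event of Proposition \ref{p:origin} occurs along some sequence $L_j\to\infty$. Fix such an environment, and let $\pi_j$ be the corresponding measures. Their masses are bounded above and below, so along a subsequence they converge weakly to a nonzero measure $\pi$ on $\bar O$. By lower semicontinuity $I(\pi)<\infty$. Hence the support of $\pi$ has Hausdorff dimension at least $\alpha$ \cite[Chapter 8]{Mat}. In particular it has the cardinality of the continuum.

Let $\nu$ be in the support. There are $\nu_j\to\nu$ and finite volume measures $\mu_j$ with $\mu_j(\Flat(\nu_j,L_j/20,C))\geq c$. A subsequence of $(\mu_j)$ converges to a Gibbs state $\mu$. There is a constant $C'$ such that, for each fixed $\rho_0$, we have $\mu_j(\Flat(\nu,\rho_0,C'))\geq c$ for all large $j$.

Erasing only the contours with at most $n$ edges is a local operation. By \eqref{e:peierls}, it reproduces $A(\sigma)$ in the ball of radius $\rho_0$ except with probability $C\rho_0^de^{-\beta n}$, under $\mu$ and under every $\mu_j$. Hence $\mu(\Flat(\nu,\rho_0,C'))\geq c$.

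Letting $\rho_0\to\infty$, we see that $\sigma$ has an interface normal to $\nu$ with positive $\mu$-probability. Every Gibbs state is a mixture of extremal ones, and these are trivial on tail events \cite[Chapter 7]{Geo}. So some extremal Gibbs state gives this event probability one.

The conclusion for $\bar O$ is unaffected by translating the environment. The environment is ergodic by (X3), so the conclusion holds almost surely. It remains to let $O$ run through a countable base of caps.
\end{proof}

\subsection{Proof of Lemma \ref{l:pinned}}\label{s:pinned}
Let $\Lambda$ be the box of Theorem \ref{t:rough} and write $\mu=\mu_\Lambda$.

\textbf{Step 1: flat points.} Let $P(y)$ be the number of edges of $\cI$ in the column over $y$. Call $y$ \emph{flat} if $|h(y)|\leq KL^\xi$, $\ov(y)\leq K$, and for every power of two $\rho\leq L$,
\begin{equation}\label{e:flat}
\sum_{|y'-y|_\infty\leq\rho}|h(y')-h(y)|\leq K\rho^{d-1+\xi},\qquad\sum_{|y'-y|_\infty\leq\rho}\big(\min(\ov(y'),\rho)+P(y')\big)\leq K\rho^{d-\kappa}.
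\end{equation}
Since $\xi>0.66$, Theorem \ref{t:rough}, Lemma \ref{l:size} and Markov's inequality show that the expected number of non-flat sites in the base is at most $CS/K$. Choose $K$ so that, on average, at least half of the sites at distance at least $L/4$ from the sides of the base are flat.

Let $y$ be such a flat site. Since $\ov(y)\leq K$, its column crosses a plaquette of $\bar A$ within distance $K+1$ of height $h(y)$. There is an edge of $\cI$ within distance $3$ of this column, next to the plaquette. Choose one by a fixed rule, and let $\cG$ be the set of chosen edges. Then $\cG\subset\cI$, and
$$|\cG|\leq S,\qquad\E\,\mu[|\cG|]\geq c_1S,$$
where $c_1>0$ does not depend on $\beta$.

If $y,y'$ are flat and $|y-y'|_\infty\leq\rho\leq L$, with $\rho$ a power of two, then their neighbourhoods in \eqref{e:flat} share at least $\rho^{d-1}$ sites. So $|h(y)-h(y')|\leq2K\rho^\xi$. This gives (a) for edges of $\cG$ at distance at most $L/50$. The two bounds in \eqref{e:flat} give (b), because $A$ and $\bar A$ differ only near $\cI$ in the region concerned.

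\textbf{Step 2: pinning.} The idea is that an interface which is thermally spread out would use mostly edges of nearly minimal coupling, and there are too few of those. Related arguments show localization for directed polymers \cite{CH}. Put $G(e)=\mu(e\in\cG)$. We divide the edges into three classes.

Call $e$ \emph{weak} if $J_e\leq1+\gamma$. Let $k=\lceil c_1S/4\rceil$. By Lemma \ref{l:count}, the probability that some interface with $|\cI|\leq C_0S$ contains $k$ weak edges is at most $(CS/k)^{dk}\fm([1,1+\gamma])^k$, with $C$ independent of $\beta$. Since $\fm$ has no atom at $1$, we can fix $\gamma>0$, independent of $\beta$, so that this is at most $e^{-S}$. By Lemma \ref{l:size}, for large $L$,
\begin{equation}\label{e:weak}
\E\sum_{e\text{ weak}}G(e)\leq c_1S/3 .
\end{equation}

Let $\mu^e$ be the measure $\mu$ with $J_e$ replaced by $1$. Call $e$ \emph{pinned} if $\mu^e(e\in\cI)>1/4$. This does not depend on $J_e$. The measure $\mu$ arises from $\mu^e$ by weighting the event that the spins of $e$ differ by $e^{-2\beta(J_e-1)}$, and normalizing. If $e$ is not pinned, then that event has $\mu^e$-probability at most $1/2$, by \eqref{e:peierls}. In this case
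$$e^{-2\beta(J_e-1)}\mu^e(e\in\cG)\leq G(e)\leq2e^{-2\beta(J_e-1)}\mu^e(e\in\cG).$$
Integrate over $J_e$, comparing the values above $1+\gamma$ with those below $1+\gamma/2$. Since $\sum_eG(e)\leq S$, we get
\begin{equation}\label{e:loose}
\E\sum_{e\text{ neither weak nor pinned}}G(e)\leq\frac{2e^{-\beta\gamma}}{\fm([1,1+\gamma/2])}\,S\leq c_1S/3,
\end{equation}
provided $\beta_0$ is large enough.

By \eqref{e:weak} and \eqref{e:loose}, the pinned edges contribute at least $c_1S/3$ to $\E\sum_eG(e)$. A pinned edge has $\mu(e\in\cI)\geq e^{-2\beta b}/4$. So by Lemma \ref{l:size} there are at most $CS$ pinned edges, and those with $G(e)<\eta$ contribute at most $C\eta S$. For small $\eta>0$ we conclude that
$$\E\sum_eG(e)\one\{G(e)\geq\eta\}\geq c_1S/4 .$$

The possible positions of edges of $\cG$ are covered by $CS/L^{d-1}$ balls of radius $L/100$. We may centre these at lattice points of $\{x_d=0\}$ which are at least $L/4$ from the sides of $\Lambda$. One of the balls contributes at least $cL^{d-1}$ to the last display. Restrict $\cG$ to this ball and translate its centre to the origin. Then (a), (b) and (c) all hold. \qed

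\begin{thebibliography}{99}

\bibitem{AD} R.~Ahlswede and D.~E. Daykin. An inequality for the weights of two families of sets, their unions and intersections. \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978).

\bibitem{Ale} K.~S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25 (1997).

\bibitem{ACR} R.~Alicandro, M.~Cicalese and M.~Ruf. Domain formation in magnetic polymer composites: an approach via stochastic homogenization. \emph{Arch. Ration. Mech. Anal.} 218 (2015).

\bibitem{ADH} A.~Auffinger, M.~Damron and J.~Hanson. \emph{50 Years of First-Passage Percolation}. American Mathematical Society, 2017.

\bibitem{BBS} M.~Bal\'azs, O.~Busani and T.~Sepp\"al\"ainen. Non-existence of bi-infinite geodesics in the exponential corner growth model. \emph{Forum Math. Sigma} 8 (2020).

\bibitem{BGP} M.~Bassan, S.~Gilboa and R.~Peled. Non-constant ground configurations in the disordered ferromagnet. arXiv:2309.06437.

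\bibitem{BHS} R.~Basu, C.~Hoffman and A.~Sly. Nonexistence of bigeodesics in integrable models of last passage percolation. arXiv:1811.04908.

\bibitem{BSS} R.~Basu, V.~Sidoravicius and A.~Sly. Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier. arXiv:2604.01214.

\bibitem{BLM} S.~Boucheron, G.~Lugosi and P.~Massart. Concentration inequalities using the entropy method. \emph{Ann. Probab.} 31 (2003).

\bibitem{BK94} A.~Bovier and C.~K\"ulske. A rigorous renormalization group method for interfaces in random media. \emph{Rev. Math. Phys.} 6 (1994).

\bibitem{BK96} A.~Bovier and C.~K\"ulske. There are no nice interfaces in $(2+1)$-dimensional SOS models in random media. \emph{J. Stat. Phys.} 83 (1996).

\bibitem{CH} P.~Carmona and Y.~Hu. On the partition function of a directed polymer in a Gaussian random environment. \emph{Probab. Theory Related Fields} 124 (2002).

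\bibitem{Cor} A.~C\'ordoba. The Kakeya maximal function and the spherical summation multipliers. \emph{Amer. J. Math.} 99 (1977).

\bibitem{Dob} R.~L. Dobrushin. Gibbs state describing coexistence of phases for a three-dimensional Ising model. \emph{Theory Probab. Appl.} 17 (1972).

\bibitem{Geo} H.-O. Georgii. \emph{Gibbs Measures and Phase Transitions}. De Gruyter, second edition, 2011.

\bibitem{Gri} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem{HH} D.~A. Huse and C.~L. Henley. Pinning and roughening of domain walls in Ising systems due to random impurities. \emph{Phys. Rev. Lett.} 54 (1985).

\bibitem{Kes} H.~Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3 (1993).

\bibitem{Lov} L.~Lov\'asz. Submodular functions and convexity. In \emph{Mathematical Programming: The State of the Art}. Springer, 1983.

\bibitem{Mar} J.~M. Marstrand. Packing planes in $\R^3$. \emph{Mathematika} 26 (1979).

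\bibitem{Mat} P.~Mattila. \emph{Geometry of Sets and Measures in Euclidean Spaces}. Cambridge University Press, 1995.

\bibitem{OAI} OpenAI. No bigeodesics in planar first-passage percolation. Preprint, github.com/openai/math, 2026.

\bibitem{Tim} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013).

\bibitem{WW} J.~Wehr and A.~Wasielak. Uniqueness of zero-temperature metastate in disordered Ising ferromagnets. arXiv:1410.2283.

\end{thebibliography}
\end{document}
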